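\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Okounkov bodies and the K-stability of Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth Fano hypersurface of degree at least $20$ is K-stable, whatever its dimension, and hence carries a K\"ahler--Einstein metric. In every degree we show that the stability threshold of a smooth $n$-dimensional Fano hypersurface is at least $(n+1)/(n+2)$. The starting point is that the mean of the concave transform of a valuation on the Okounkov body controls how the equation of the hypersurface can be written as a sum of products.
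\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Okounkov bodies}

Let $L$ be an ample line bundle on a complex projective manifold $X$ of dimension $n$. The orders of vanishing of sections along a flag of subvarieties define a convex body $\Delta(L)\subset\mathbb{R}^n$, the Okounkov body \cite{LM}. By Boucksom--Chen \cite{BC}, a filtration of the section ring gives a concave function on $\Delta(L)$, its concave transform, whose law describes the asymptotic distribution of the jumping numbers. For the filtration defined by a divisorial valuation $v$, we write $S(v)$ for the mean value of this function. It is the expected order of vanishing of a section along $v$.

\subsection{Test configurations}

Witt Nystr\"om \cite{WN} attached a filtration, and thus a concave function on $\Delta(L)$, to every test configuration. His motivation was the toric case, where questions about K-stability become questions about a polytope.

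For Fano manifolds this point of view leads to a numerical criterion. Suppose that $-K_X=rL$, let $A(v)$ denote the log discrepancy, and put
$$\delta(X):=\inf_v\frac{A(v)}{rS(v)}.$$
Then $X$ is K-semistable if and only if $\delta(X)\geq1$, and K-stable if and only if $\delta(X)>1$ \cite{Fuj2,Li,FO,BJ,LXZ}. A K-stable Fano manifold has a K\"ahler--Einstein metric \cite{CDS,Tian2}. For general polarizations the corresponding existence theorem needs uniform K-stability \cite{Tru,JLiu}.

\subsection{Fano hypersurfaces}

Let $X=\{F=0\}\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\leq n+1$, and let $L$ be the hyperplane class. The Fano index is $r=n+2-d$. A long-standing conjecture asserts that $X$ is K-stable as soon as $d\geq3$.

The conjecture holds for Fermat hypersurfaces \cite{Tian1,Zh}, and therefore for general hypersurfaces. It holds for all smooth $X$ of index one, by Fujita \cite{Fuj1}, and of index two, by Abban--Zhuang \cite{AZ1}. Cubic threefolds and fourfolds were treated by Liu--Xu \cite{LX} and Liu \cite{Liu}, and Spotti--Sun \cite{SS} reduced the case of all cubics to a gap conjecture for volumes of singularities. The widest range of degrees known to us is due to Abban--Zhuang \cite{AZ2}, who require $n\geq r^3$, that is, $d\geq n+2-n^{1/3}$.

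Our main result removes any relation between the degree and the dimension.

\begin{theorem}\label{main}
Every smooth Fano hypersurface $X\subset\PP^{n+1}$ of degree $d\geq20$ is K-stable. In particular it admits a K\"ahler--Einstein metric.
\end{theorem}

We do not settle the degrees $3\leq d\leq19$. In those degrees we come within a factor $1-1/(n+2)$ of K-semistability.

\begin{theorem}\label{alld}
Every smooth Fano hypersurface $X\subset\PP^{n+1}$ of degree $d\geq2$ satisfies
$$\delta(X)\geq\frac{n+1}{n+2}.$$
\end{theorem}

Both results rest on the following statement. Put
$$\mu(v):=(n+1)S(v)-A(v).$$
On projective space this number is never positive. On a hypersurface, a positive value forces the equation to have a special shape.

\begin{theorem}\label{dec}
Let $v$ be a divisorial valuation on $X$, and let $h_1,\dots,h_{n+2}$ be a basis of the linear forms. Then there are forms $G_j$ of degree $d-1$ such that
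$$F=\sum_{j=1}^{n+2}h_jG_j\qquad\text{and}\qquad v(G_j)\geq\mu(v)\quad\text{for all }j.$$
\end{theorem}

Since $X$ is smooth, the ideal generated by the $G_j$ cannot be very singular, and this bounds $\mu(v)$ in terms of $A(v)$. A first bound of this kind gives Theorem \ref{alld}. A better one holds along subvarieties of large dimension. To reach such a subvariety we use an optimal destabilizing test configuration, and show that any sufficiently small set of independent linear forms is a regular sequence on its central fiber.

Several ingredients are borrowed. Refining a filtration along a flag is the method of Abban--Zhuang \cite{AZ1}. The use of vanishing theorems to bound degrees of generators goes back to Bertram--Ein--Lazarsfeld \cite{BEL}. Minimal exponents were applied to the GIT stability of hypersurfaces by Park \cite{Park}.

\subsection{Organization of the paper}

Section \ref{secok} fixes notation and recalls the facts on Okounkov bodies and multiplier ideals that we need.

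Theorem \ref{dec} is proved in Section \ref{secdec}.

Section \ref{seccof} estimates the log canonical threshold of the ideal of the $G_j$, and contains the proof of Theorem \ref{alld}.

In Section \ref{sectc} we study optimal test configurations.

Theorem \ref{main} is proved in Section \ref{secmain}.

\section{The Okounkov body of a hypersurface}\label{secok}

Throughout, $X=\{F=0\}\subset\PP^{n+1}$ is smooth of degree $2\leq d\leq n+1$, and
$$e:=d-1,\qquad r:=n+2-d,\qquad\text{so that}\qquad n+1=r+e.$$
The letter $e$ never denotes Euler's number, and logarithms are natural. We write $R=\bigoplus_mR_m$ for the homogeneous coordinate ring of $X$. For $m<d$ we identify $R_m$ with the space of forms of degree $m$. Divisorial valuations are taken to be integer valued.

A basis of a filtered vector space is \emph{compatible} if each step of the filtration is spanned by basis vectors. Any two filtrations have a common compatible basis. If $(s_i)$ is a basis of $R_m$ compatible with a divisorial valuation $v$, then by \cite{BC,BJ}
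$$S_m(v):=\frac{1}{m\dim R_m}\sum_iv(s_i)\longrightarrow S(v).$$

Let $X=X_0\supset X_1\supset\dots\supset X_{n-1}$ be smooth linear sections, $\dim X_j=n-j$. Completing this flag by a point, we get as Okounkov body the simplex
$$\{x\in\mathbb{R}^n_{\geq0}:\ x_1+\dots+x_{n-1}+x_n/d\leq1\},$$
with barycenter $(1,\dots,1,d)/(n+1)$. We will use the barycenter in the form of the two limits
\begin{align}
\frac{1}{m\dim R_m}\sum_{\beta\in\mathbb{N}^j,\,|\beta|\leq m}(m-|\beta|)\,h^0(X_j,\OO(m-|\beta|))&\longrightarrow\frac{n+1-j}{n+1},\label{bar1}\\
\frac{1}{m\dim R_m}\sum_{\beta\in\mathbb{N}^{n-1},\,|\beta|\leq m}\frac{d^2(m-|\beta|)^2}{2}&\longrightarrow\frac{d}{n+1}.\label{bar2}
\end{align}
Both follow at once from $h^0(X_j,\OO(k))\sim dk^{n-j}/(n-j)!$.

Our reference for multiplier ideals is \cite[Chapter 9]{Laz}. Recall that $f\in\JJ(\fa^t)$ if and only if $u(f)>tu(\fa)-A(u)$ for all divisorial valuations $u$. We write $\lct_Z(\fa)$ for the log canonical threshold at the generic point of a subvariety $Z$. Besides Nadel vanishing we use four facts. In the first three, $Y$ is smooth.

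\begin{enumerate}
\item[(M1)] Let $Y'\subset Y$ be a smooth divisor, and $D$ an effective $\mathbb{Q}$-divisor whose support does not contain $Y'$. There is an ideal $\mathrm{Adj}\subset\JJ(D)$, the adjoint ideal, for which restriction gives an exact sequence
$$0\to\JJ(D)\otimes\OO(-Y')\to\mathrm{Adj}\to\JJ(Y',D|_{Y'})\to0.$$
\item[(M2)] Thresholds do not increase under restriction to a smooth subvariety. If $y_1,\dots,y_k\in\fa$ are part of a regular system of parameters at a point $x$, with zero set $V$, then
$$\lct_x(\fa)=k+\lct_x(\fa\OO_V),$$
and the pair $(Y,\sum_i\{y_i=0\}+\fa^{\lct_x(\fa)-k})$ is log canonical at $x$. This is inversion of adjunction.
\item[(M3)] If $\dim Y=k$ and $\fa$ is primary to the maximal ideal of $x$, with Samuel multiplicity $\mathrm{mult}(\fa)$, then $\lct_x(\fa)^k\,\mathrm{mult}(\fa)\geq k^k$ \cite{dFEM}.
\item[(M4)] If an ideal $\fa$ on a klt variety is generated by $k$ elements, then $\JJ(\fa^k)\subset\fa$. This is Skoda's theorem.
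\end{enumerate}

\section{Filtered linear series and the equation}\label{secdec}

In this section we prove Theorem \ref{dec}. Fix $0<\lambda<n+1$ and a large integer $m$, and put $\varepsilon:=\lambda/(m\dim R_m)<1$.

By a \emph{system} on a smooth linear section $Y$ of $X$ we mean a finite family $\WW$ of spaces $W_i=H^0(Y,\OO(k_i))$, each with a decreasing filtration $\mathcal{F}$. An \emph{adapted divisor} is a divisor $\varepsilon\sum_s\mathrm{div}(s)$, where $s$ runs through a compatible basis of each $W_i$. Let $\mathfrak{b}_{i,\tau}$ be the base ideal of $\mathcal{F}^\tau W_i$, and set
$$\JJ(\WW):=\JJ\Big(\prod_{i,\tau}\mathfrak{b}_{i,\tau}^{\,\varepsilon\dim\gr^\tau W_i}\Big).$$
Every adapted divisor $D$ satisfies $\JJ(D)\subset\JJ(\WW)$. Since $\varepsilon<1$, equality holds when the bases are general.

Suppose that $\dim Y\geq2$ and that $Y'=\{h=0\}$ is a smooth hyperplane section. Filtering $W_i$ by the order of vanishing along $Y'$ gives the quotients $H^0(Y',\OO(k_i-b))$, $0\leq b\leq k_i$. With the filtrations induced by $\mathcal{F}$, these form a system $\WW'$ on $Y'$. Compatible bases of the quotients lift to a compatible basis of $W_i$ whose elements have the form $h^bs$. Hence, for every divisor $D''$ adapted to $\WW'$, there is a divisor adapted to $\WW$ of the form
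\begin{equation}\label{lift}
D=\gamma Y'+D',\qquad\gamma\geq0,\qquad D'|_{Y'}=D''.
\end{equation}

Let $\WW_0$ be the system on $X_0=X$ consisting of $R_m$, filtered by $v$. Given $\WW_j$ on $X_j$, put $\JJ_j:=\JJ(\WW_j)$. For $j\leq n-2$, choose a smooth hyperplane section $X_{j+1}\subset X_j$ that contains no associated point of $\OO_{X_j}/\JJ_j$, and let $\WW_{j+1}:=\WW_j'$.

The degree of a divisor adapted to $\WW_j$ does not depend on these choices. By (\ref{bar1}), such a divisor is $\mathbb{Q}$-linearly equivalent to $\lambda_jL$, where
$$\lambda_j\longrightarrow\lambda\,\frac{n+1-j}{n+1}\qquad\text{as }m\to\infty.$$
We may therefore assume that $\lambda_j<n+1-j$ for all $j$. Let $P_j$ be the linear span of $X_j$.

\begin{lemma}\label{flag}
Let $m$ be large. For every $j\leq n-1$, the form $F|_{P_j}$ is a sum of products of a linear form and an element of $H^0(X_j,\JJ_j(e))$.
\end{lemma}

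\begin{proof}
We use descending induction on $j$. On the plane curve $C=X_{n-1}$ write $\JJ_{n-1}=\OO_C(-E)$, and pick a point $o$ outside $E$. Choose bases of the $W_i$ that are compatible also with the order of vanishing at $o$, and let $D$ be the resulting adapted divisor. Then $E\leq D-(\ord_oD)\,o$. The $N_i=dk_i+O(1)$ basis vectors of $W_i$ have distinct orders at $o$, so
$$\deg E\leq\varepsilon\sum_i\Big(N_idk_i-\frac{N_i(N_i-1)}{2}\Big).$$
By (\ref{bar2}) the right hand side tends to $\lambda d/(n+1)<d$. Thus $E$ has length at most $e$, and its ideal in the plane $P_{n-1}$ is generated in degrees at most $e$. This ideal contains $F|_{P_{n-1}}$, which proves the case $j=n-1$.

Now let $j\leq n-2$ and $X_{j+1}=\{h=0\}$. Take a general divisor $D''$ adapted to $\WW_{j+1}$, so that $\JJ(D'')=\JJ_{j+1}$, and let $D$ and $D'$ be as in (\ref{lift}). Away from $X_{j+1}$ we have $\JJ(D')=\JJ(D)\subset\JJ_j$. So the image of $\JJ(D')$ in $\OO_{X_j}/\JJ_j$ is supported in $X_{j+1}$. By the choice of $X_{j+1}$ it is zero, that is,
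\begin{equation}\label{incl}
\JJ(D')\subset\JJ_j .
\end{equation}
Since $K_{X_j}=(d-2-n+j)L$, we have
$$(e-1)L-K_{X_j}-D'\equiv(n-j-\lambda_{j+1})L,$$
and this is ample. Nadel vanishing gives $H^1(X_j,\JJ(D')(e-1))=0$. By (M1), every section of $\JJ_{j+1}(e)$ lifts to a section of $\mathrm{Adj}(e)$.

By induction $F|_{P_{j+1}}=\sum l_iG_i$, with $l_i$ linear and $G_i$ sections of $\JJ_{j+1}(e)$. Extend the $l_i$ to $P_j$, and lift the $G_i$ to sections $\tilde G_i$ of $\mathrm{Adj}(e)$. Then
$$F|_{P_j}=\sum l_i\tilde G_i+hG$$
for some form $G$ of degree $e$. On $X_j$ the section $hG=-\sum l_i\tilde G_i$ belongs to $\mathrm{Adj}$ and vanishes on $X_{j+1}$. By (M1), $G$ is a section of $\JJ(D')(e)$. By (\ref{incl}), $G$ and all the $\tilde G_i$ are sections of $\JJ_j(e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
Every section $G$ of $\JJ_0(e)$ satisfies $v(G)>\lambda S_m(v)-A(v)$. Choose $\lambda$ close to $n+1$, and then $m$ large, so that the right hand side exceeds $\lceil\mu(v)\rceil-1$. Then $v(G)\geq\mu(v)$. Apply Lemma \ref{flag} with $j=0$, and expand the linear forms in the basis $(h_j)$.
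\end{proof}

\section{The ideal of cofactors}\label{seccof}

In this section we fix an identity $F=\sum h_jG_j$, with $h_j$ linear and $G_j$ of degree $e$. Let $\fg\subset\OO_X$ be the ideal generated by the $G_j$.

We first prove Theorem \ref{alld}, using the minimal exponent $\tilde\alpha$ of a hypersurface singularity. We need the following facts.
\begin{enumerate}
\item[(i)] The minimal exponent is lower semicontinuous in the point, and does not increase under restriction to a smooth subvariety \cite[Theorem E]{MP}.
\item[(ii)] A form of degree $d\geq2$ in $n+2$ variables with an isolated singularity has $\tilde\alpha=(n+2)/d$ at the origin (see \cite{MP}).
\item[(iii)] For regular functions $f_j$ on a smooth variety $Y$, the minimal exponent of $\sum y_jf_j$ on $Y\times\C^k$ equals the log canonical threshold of the ideal $(f_1,\dots,f_k)$ \cite{Mus}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{alld}]
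The polynomial $\sum y_jG_j(x)$ is homogeneous, so its minimal exponent is attained at the origin. Its restriction to the subspace $\{y_j=h_j(x)\}$ is $F$. Hence the ideal $(G_j)$ has threshold at least $(n+2)/d$ on $\C^{n+2}$, and therefore on $\PP^{n+1}$. This ideal contains $F$, so (M2) gives
$$\lct(\fg)\geq\frac{n+2}{d}-1=\frac rd.$$
For a divisorial valuation $v$, take the $G_j$ as in Theorem \ref{dec}. We get $dA(v)\geq r\mu(v)$, which is the same as $(n+2)A(v)\geq(n+1)rS(v)$.
\end{proof}

The next lemma is a special case of the generalized principal ideal theorem of Eisenbud--Evans \cite{EE}.

\begin{lemma}\label{rank}
Let $W\subset\PP^{n+1}$ be an irreducible subvariety. Let $l_1,\dots,l_k$ be linear forms and $Q_1,\dots,Q_k$ forms of degree $e$, such that $\nabla F=\sum l_j\nabla Q_j$ on the cone over $W$. Then at a general point of $W$ the vectors $\nabla Q_j$ span a space of dimension at least $\dim W+1$.
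\end{lemma}

\begin{proof}
Let $\rho$ be the generic rank of the $\nabla Q_j$. On a suitable resolution $\tilde W$ of $W$, the image of the map $\OO^k\to\OO(e-1)^{n+2}$ that they define is a locally free sheaf $\mathcal{N}$ of rank $\rho$. The forms $l_j$ give a section of $\mathcal{N}(1)$ that maps to $\nabla F$. Since $X$ is smooth, this section has no zeros, so $c_\rho(\mathcal{N}(1))=0$.

On the other hand $\mathcal{N}$ is globally generated. If $\rho\leq\dim W$, then
$$c_\rho(\mathcal{N}(1))\cdot L^{\dim W-\rho}=\sum_{i=0}^{\rho}c_i(\mathcal{N})\cdot L^{\dim W-i}\geq\deg W>0,$$
a contradiction.
\end{proof}

Let $W$ be an irreducible subvariety of the zero set of $\fg$. On the cone over $W$ we have $\nabla F=\sum h_j\nabla G_j$. By Lemma \ref{rank}, $\dim W$ of the $G_j$ have independent differentials on $X$ at a general point of $W$. In particular
\begin{equation}\label{crude}
\lct_W(\fg)\geq\dim W.
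\end{equation}

\begin{proposition}\label{lctbound}
Assume that $e\geq4$. Let $Z$ be an irreducible subvariety of the zero set of $\fg$, of dimension $z$, and put $b:=e\cdot\lct_Z(\fg)$. If $b\leq r$, then
$$(z+1)(e-1-\log e)<\frac{4b}{e}+4.$$
\end{proposition}

\begin{proof}
Put $t:=(r+n)/e$ and $J:=\JJ(\fg^t)$, and let $\Sigma$ be the subscheme defined by $J$. By (\ref{crude}) we have $\dim\Sigma\leq t$ and $z\leq r/e$. In particular $z+t\leq3n/e<n$.

\emph{Step 1: generators of $J$.} Nadel vanishing gives $H^i(X,J(k))=0$ for $i>0$ and $k>te-r=n$. Let $I$ be the ideal sheaf of $\Sigma$ in $\PP^{n+1}$, and put $m:=n+\lfloor t\rfloor+2$. For $1\leq i\leq\lfloor t\rfloor+1$, the group $H^i(I(m-i))$ injects into $H^i(X,J(m-i))=0$. For larger $i$ it vanishes because $\dim\Sigma\leq\lfloor t\rfloor$. So $I$ is $m$-regular, and $J(m)$ is globally generated.

\emph{Step 2: an upper bound.} Let $x$ be a general point of $Z$. Choose $z$ of the $G_j$ with independent differentials on $X$ at $x$, and let $V\subset X$ be the germ of their zero set. The ideal $\fg':=\fg\OO_V$ is nonzero, since otherwise $\Sigma$ would contain $V$, which has dimension $n-z>t$. By (M2) we have $\lct_x(\fg')=b/e-z$. Let $u$ be a divisorial valuation on $V$ that computes this threshold.

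In local coordinates in which $V$ is a factor of $X$, extend $u$ to a valuation $\tilde u$ by giving each of the $z$ equations of $V$ the weight $u(\fg')$. Then
$$\tilde u(\fg)=u(\fg'),\qquad A(\tilde u)=A(u)+zu(\fg')=\frac be\,u(\fg').$$
It follows that $u(J\OO_V)\geq\tilde u(J)\geq(t-b/e)u(\fg')$. Since $te-b\geq n$, we obtain
\begin{equation}\label{upper}
\lct_x(J\OO_V)\leq\frac{b-ze}{te-b}\leq\frac{b-ze}{n}.
\end{equation}

\emph{Step 3: a lower bound.} Cut $V$ by $\lfloor t\rfloor$ general hyperplanes through $x$. The result is a smooth germ $V'$ of dimension $k=n-z-\lfloor t\rfloor\geq1$, which meets $\Sigma$ only at $x$. The point $x$ is then an isolated solution in $\PP^{n+1}$ of the following equations: $F$, the $z$ equations of $V$, the hyperplanes, and $k$ general sections of $J(m)$. B\'ezout's theorem gives
$$\mathrm{mult}(J\OO_{V'})\leq de^zm^k.$$
By (M2) and (M3),
\begin{equation}\label{lower}
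\lct_x(J\OO_V)\geq\frac km(de^z)^{-1/k}\geq\frac{k-\log d-z\log e}{m}.
\end{equation}

\emph{Step 4: conclusion.} Put $Q:=n-z-t-\log d-z\log e$. We have $Q\leq n$ and $m\leq n+t+2$. So (\ref{upper}) and (\ref{lower}) give
$$b-ze\geq\frac{n}{n+t+2}\max(Q,0)\geq Q-t-2.$$
Thus $z(e-1-\log e)\leq b-n+2t+2+\log d$. Add $e-1-\log e$ to both sides, and use $n=r+e-1$ and $2t=4r/e+2-2/e$. This yields
$$(z+1)(e-1-\log e)\leq b-r+\frac{4r}{e}+4-\frac2e+\log\Big(1+\frac1e\Big).$$
The last two terms have negative sum. Moreover $b-r+4r/e\leq4b/e$, because $b\leq r$ and $e\geq4$.
\end{proof}

\section{Optimal test configurations}\label{sectc}

In this section we assume that $\delta(X)\leq1$. We use the following result of Liu--Xu--Zhuang \cite[Theorem 1.2]{LXZ} and Blum--Liu--Zhou \cite{BLZ}.

\begin{theorem}\label{opt}
Let $X$ be a Fano manifold with $\delta(X)\leq1$. Then $\delta(X)$ is computed by a divisorial valuation $v$. This valuation is induced by a special test configuration $\mathcal{X}$, whose central fiber satisfies $\delta(\mathcal{X}_0)=\delta(X)$.
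\end{theorem}

Fix such a $v$, and put
$$c:=\frac{A(v)}{S(v)}\leq r,\qquad\ell:=n+1-c\geq e,\qquad\kappa:=\exp(-1),\qquad p:=\Big\lceil\frac{\kappa c}{\ell}\Big\rceil.$$

Let $\mathcal{R}\subset R[t,t^{-1}]$ be the Rees algebra of $v$, spanned by the elements $t^{-k}f$ with $v(f)\geq k$. Let $B:=\mathcal{R}/(t)=\gr_vR$, and write
$$Y=\Spec R,\qquad\mathcal{Y}=\Spec\mathcal{R},\qquad Y_0=\Spec B.$$

We recall the standard description of these cones. The closure $\mathcal{L}$ of a general hyperplane section is a $\mathbb{Q}$-Cartier Weil divisor on $\mathcal{X}$ with $r\mathcal{L}\sim-K_{\mathcal{X}}$, and $\mathcal{R}=\bigoplus_mH^0(\mathcal{X},m\mathcal{L})$. The sheaves $\OO(m\mathcal{L})$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}, and for $m\geq0$ they have no higher cohomology. Hence $B=\bigoplus_mH^0(\mathcal{X}_0,m\mathcal{L}_0)$. So $Y_0$ is a cone over a klt Fano variety, taken with respect to a Weil divisor proportional to the anticanonical class. Such a cone is klt \cite{Kol}, and in particular Cohen--Macaulay.

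Call a valuation on $Y_0$ \emph{homogeneous} if it is invariant under the scaling action given by the degree $m$. A homogeneous divisorial valuation $u$ whose center is not the vertex descends to $\mathcal{X}_0$ with the same log discrepancy. So $\delta(\mathcal{X}_0)=\delta(X)$ implies
\begin{equation}\label{stab}
A_{Y_0}(u)\geq c\,S(u),
\end{equation}
where $S$ is now computed from the spaces $B_m$. These have the same dimensions as the $R_m$. We use the notation $S$ also for other filtrations of $B$.

\begin{proposition}\label{regular}
Any $p$ linearly independent elements $h_1,\dots,h_p\in B_1$ form a regular sequence. For $k\leq p-1$ the ring $B/(h_1,\dots,h_k)$ is reduced.
\end{proposition}

\begin{proof}
Let $k\leq p-1$, so that
\begin{equation}\label{ksmall}
k\ell<\kappa c.
\end{equation}
Assume that $h_1,\dots,h_k$ is a regular sequence. Put $\fl=(h_1,\dots,h_k)$ and $\bar B=B/\fl$. We show that $\bar B$ is reduced and that $h:=h_{k+1}$ is not a zero divisor in it. This is clear for $k=0$, so let $k\geq1$.

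The ring $B$ is a free module over $\C[h_1,\dots,h_k]$, and $\fl^j/\fl^{j+1}=\Sym^j(\C^k)\otimes\bar B$. For each $i$,
$$\sum_{j\geq1}\dim(h_i^jB)_m\sim\frac{dm^{n+1}}{(n+1)!}.$$
So the $\fl$-adic filtration has $S=k/(n+1)$.

\emph{Step 1: $\bar B$ is reduced.} By (\ref{stab}), every homogeneous $u$ not centered at the vertex satisfies $A(u)\geq ck\,u(\fl)/(n+1)$. Away from the vertex we therefore have
$$\lct(\fl)\geq k-\frac{k\ell}{n+1}>k-\frac12,$$
by (\ref{ksmall}). Localize at the generic point of a component of $\Spec\bar B$, and suppose that $\fl$ is not the maximal ideal. Then there is an $f\notin\fl$ with $f^2\in\fl$. Every divisorial valuation $u$ satisfies
$$u(f)\geq\tfrac12u(\fl)>ku(\fl)-A(u).$$
Thus $f\in\JJ(\fl^k)$, which contradicts (M4). So $\bar B$ is generically reduced. Being Cohen--Macaulay, it is reduced.

It also follows that $Y_0$ is smooth at the generic point of each component $\Gamma$ of $\Spec\bar B$. Hence $A(\ord_\Gamma)=k$.

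\emph{Step 2: two filtrations.} Suppose that $h$ is a zero divisor in $\bar B$. Let $V^0$ be the union of the components on which $h$ vanishes, and $V^+$ the union of the others. Both are nonempty. Let $B^+$ be the coordinate ring of $V^+$. Define $0<\theta\leq1$ by
$$\dim\big(B^+[y_1,\dots,y_k]\big)_m\sim\theta\,\frac{dm^n}{n!},$$
where the variables $y_i$ have degree one. Let $\nu^0$ and $\nu^+$ be the minima of $\ord_\Gamma$ over the components $\Gamma$ of $V^0$ and of $V^+$. Since $B/\fl^j$ has no embedded points, $\min(\nu^0,\nu^+)$ is the $\fl$-adic order.

We claim that
\begin{equation}\label{two}
S(\nu^0)\geq\frac{k+\theta}{n+1},\qquad S(\nu^+)\geq\frac{k+\log(1/\theta)-1+\theta}{n+1}.
\end{equation}

For the first inequality, choose a homogeneous basis of $\bar B$ compatible with the powers of $h$, and lift it to elements of the form $h^jf$. Multiplying by monomials in $h_1,\dots,h_k$ gives a basis of $B$, and
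$$\nu^0(h_1^{\beta_1}\cdots h_k^{\beta_k}h^jf)\geq|\beta|+j.$$
The exponents $|\beta|$ contribute $k/(n+1)$ to $S(\nu^0)$. Since $h^j\bar B\cong B^+(-j)$ for $j\geq1$, the exponents $j$ contribute $\theta/(n+1)$.

For the second inequality, take a basis $(f_i)$ of $B_m$ compatible with both $\nu^0$ and $\nu^+$. Fix integers $g,j\geq0$, and consider the $f_i$ with $\nu^+(f_i)=j\leq\nu^0(f_i)+g$. The corresponding elements $h^gf_i$ lie in $\fl^j$. They are linearly independent modulo $\{\nu^+>j\}$, because $h$ is a unit at the generic points of $V^+$. So they have independent images in $\Sym^j(\C^k)\otimes B^+_{m+g-j}$. Summing over $j$ gives
$$\#\{i:\nu^+(f_i)\leq\nu^0(f_i)+g\}\leq\dim\big(B^+[y_1,\dots,y_k]\big)_{m+g}.$$
On the other hand
$$\sum_i\nu^+(f_i)=\sum_i\min(\nu^0,\nu^+)(f_i)+\sum_{g\geq0}\#\{i:\nu^+(f_i)>\nu^0(f_i)+g\}.$$
Divide by $m\dim B_m$ and let $m\to\infty$. We obtain
$$S(\nu^+)-\frac{k}{n+1}\geq\int_0^\infty\big(1-\theta(1+x)^n\big)_+\,dx\geq\int_0^\infty\big(1-\theta\exp((n+1)x)\big)_+\,dx.$$
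The last integral equals $(\log(1/\theta)-1+\theta)/(n+1)$. This proves (\ref{two}).

\emph{Step 3: conclusion.} The function $\log(1/\theta)-1+\theta$ is decreasing on $(0,1]$, and equals $\kappa$ at $\theta=\kappa$. So one of the two bounds in (\ref{two}) is at least $(k+\kappa)/(n+1)$. Hence some component $\Gamma$ has $S(\ord_\Gamma)\geq(k+\kappa)/(n+1)$. Now (\ref{stab}) gives $k(n+1)\geq c(k+\kappa)$. This says that $k\ell\geq\kappa c$, contrary to (\ref{ksmall}).
\end{proof}

From now on $h_1,\dots,h_{n+2}$ is a basis of $R_1$ compatible with $v$, ordered so that the weights $a_j:=v(h_j)$ satisfy
$$0=a_1\leq a_2\leq\dots\leq a_{n+2}.$$
The initial forms $\bar h_j\in B_1$ are linearly independent, so Proposition \ref{regular} applies to them. Write $\mu=\mu(v)$, and let $\Lambda_q\subset\C^{n+2}$ be the subspace $\{h_j=0\text{ for }j>q\}$.

We draw two consequences. The first improves Theorem \ref{dec}.

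\begin{lemma}\label{improve}
Let $\sigma\leq a_p$ be a real number and $q:=\#\{j:a_j<\sigma\}$. Then $F=\sum h_jG_j$, where $v(G_j)\geq\mu$ for all $j$, and $v(G_j)\geq\mu+\sigma-a_j$ for $j\leq q$.
\end{lemma}

\begin{proof}
Start with the forms $G_j$ of Theorem \ref{dec}. On $X$ we have $\sum_{j\leq q}h_jG_j=-\sum_{j>q}h_jG_j$, so this sum has weight at least $\mu+\sigma$. Suppose that
$$\tau:=\min_{j\leq q}\big(a_j+v(G_j)\big)<\mu+\sigma.$$
Then the terms of weight $\tau$ give a relation among $\bar h_1,\dots,\bar h_q$ in $B$. As $q<p$, this is a Koszul relation. Lifting it, we get a skew-symmetric matrix $(U_{jk})_{j,k\leq q}$ of forms of degree $e-1$, such that replacing $G_j$ by $G_j-\sum_kh_kU_{jk}$ for $j\leq q$ increases $\tau$. The polynomial $\sum h_jG_j$ does not change. Since $\tau$ is an integer, the process stops after finitely many steps.
\end{proof}

The second consequence allows us to raise the smallest weights to a common value $s$. The resulting valuation has a large center.

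\begin{lemma}\label{raise}
Let $q\leq p-1$ and $s$ be as in one of the following two cases:
\begin{enumerate}
\item[(a)] $s=a_p$ and $q=\#\{j:a_j<s\}$;
\item[(b)] $q\geq1$ and $s=a_q<a_{q+1}$.
\end{enumerate}
Then there is a valuation $u$ on $X$ such that
$$A(u)=A(v)-rs+\sum_{j\leq q}(s-a_j),\qquad u(G)\geq v(G)-ks\quad\text{for }G\in R_k.$$
In case (a) the center $Z$ of $u$ has dimension at least $p-1$, and the cone over $Z$ contains a subspace $\Lambda_q\oplus\C\xi$ with $\xi\neq0$. In case (b) the center is $\PP(\Lambda_q)$.
\end{lemma}

\begin{proof}
Put $\tilde h_j=t^{-a_j}h_j\in\mathcal{R}$, and let $\Gamma\subset Y_0$ be a component of $\{\bar h_1=\dots=\bar h_q=0\}$. By Proposition \ref{regular}, the functions $t,\tilde h_1,\dots,\tilde h_q$ form a regular system of parameters of $\mathcal{Y}$ at the generic point of $\Gamma$. Let $w$ be the monomial valuation with
$$w(t)=1,\qquad w(\tilde h_j)=s-a_j\quad(j\leq q).$$
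It is invariant under both scaling actions on $\mathcal{Y}$. For homogeneous $f\in R$ we have $w(f)\geq v(f)$, since $t^{-v(f)}f\in\mathcal{R}$. Moreover $w(h_j)=s$ for $j\leq q$, and $w(h_j)\geq s$ for all $j$.

The log discrepancy of $w$ for the pair $(\mathcal{Y},Y_0)$ is $\sum_{j\leq q}(s-a_j)$. The log discrepancy of the divisor $Y_0$ for the pair $(Y\times\C,Y\times\{0\})$ is $A(v)$. By invariance, the restriction of $w$ to $Y$ therefore has log discrepancy $A(v)+\sum_{j\leq q}(s-a_j)$; compare \cite[Section 4]{BHJ}.

Define $u(G):=w(G)-ks$ for $G\in R_k$. The minimum of $w$ on $R_1$ is $s$; for $q=0$ this holds because $w=v$ and $s=0$. So $u$ is the order of vanishing for a valuation on $X$. Shifting by the degree changes the log discrepancy by $-rs$, because $-K_X=rL$. This gives the two formulas.

The cone over the center of $u$ is the closure of the point of $\C^{n+2}$ whose coordinates are the classes of the $h_j/t^s$ in the residue field of $w$. For $j\leq q$ these classes are algebraically independent. If $a_j>s$, the class is zero. This settles case (b).

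In case (a) the first $q$ classes are algebraically independent over $\C(\Gamma)$, and the class with $a_j=s$ is $\bar h_j|_\Gamma$. So the cone over $Z$ is $\Lambda_q\times\bar Z$, where $\bar Z$ is the closure of the image of $\Gamma$ under the functions $\bar h_j$ with $a_j=s$. By Proposition \ref{regular}, the common zero set of $\bar h_{q+1},\dots,\bar h_p$ has codimension $p-q$ in $\Gamma$. These functions are thus algebraically independent on $\Gamma$, and $\dim\bar Z\geq p-q\geq1$. Any nonzero point $\xi$ of the cone $\bar Z$ has the required property.
\end{proof}

\section{K-stability}\label{secmain}

We now prove Theorem \ref{main}. Let $d\geq20$, suppose that $\delta(X)\leq1$, and keep the notation of Section \ref{sectc}. Since $\mu=\ell S(v)>0$, we may define
$$\alpha:=\frac{\mu}{e},\qquad a:=\frac{A(v)}{\alpha}=\frac{ec}{\ell}.$$
Then
\begin{equation}\label{assume}
a\leq r,\qquad p\geq\max\Big(1,\frac{\kappa a}{e}\Big).
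\end{equation}
We derive a contradiction by comparing $a_p$ with $\alpha$.

\subsection{The case $a_p\geq\alpha$}

Let $q=\#\{j:a_j<\alpha\}$, so that $1\leq q\leq p-1$, and let $s=a_q<\alpha$. Take the $G_j$ from Lemma \ref{improve} with $\sigma=\alpha$, and take $u$ from Lemma \ref{raise}(b). Then $u(G_j)\geq e(\alpha-s)>0$ for all $j$. Moreover
$$u(G_j)\geq d(\alpha-s)+(s-a_j)\quad(j\leq q),\qquad u(h_j)\geq\alpha-s\quad(j>q).$$

All the $G_j$ vanish on the center $\PP(\Lambda_q)$ of $u$, so $\nabla F=\sum_{j\leq q}h_j\nabla G_j$ on $\Lambda_q$. By Lemma \ref{rank}, the vectors $\nabla G_1,\dots,\nabla G_q$ are independent at a general point of $\Lambda_q$. Hence so are $\nabla F,\nabla G_1,\dots,\nabla G_{q-1}$.

The conormal space of $\PP(\Lambda_q)$ in $\PP^{n+1}$ has dimension $n+2-q$, and it is spanned by the $h_j$ with $j>q$. So $G_1,\dots,G_{q-1}$, together with $n+2-2q$ of these linear forms, give a regular system of parameters of $X$ at the generic point of the center. The log discrepancy $A(u)$ is at least the sum of the values of $u$ on these parameters. Using the formula for $A(u)$ and $s=a_q$, we get
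$$A(v)-rs\geq\big((q-1)d+n+2-2q\big)(\alpha-s)=\big(r+q(d-2)\big)(\alpha-s).$$
Thus $A(v)>r\alpha$, which contradicts (\ref{assume}).

\subsection{The case $a_p<\alpha$}

Let $s=a_p$ and $q=\#\{j:a_j<s\}$. Take the $G_j$ from Lemma \ref{improve} with $\sigma=s$, and let $\fg\subset\OO_X$ be the ideal they generate. Take $u$, $Z$ and $\xi$ from Lemma \ref{raise}(a). Then
\begin{equation}\label{weights}
u(\fg)\geq e(\alpha-s)>0,\qquad u(G_j)\geq e(\alpha-s)+(s-a_j)\quad(j\leq q).
\end{equation}
In particular all the $G_j$ vanish on $Z$.

We may assume that $h_j(\xi)=0$ for $j\leq q$. Put $G_*=\sum_{j>q}h_j(\xi)G_j$. On $\Lambda_q\oplus\C\xi$ we have
$$\nabla F=\sum_{j\leq q}h_j\nabla G_j+y\nabla G_*,$$
where $y$ is the coordinate along $\xi$. By Lemma \ref{rank}, the $q+1$ gradients on the right are independent at a general point of this subspace. Therefore $\nabla F,\nabla G_1,\dots,\nabla G_q$ are independent there, and hence at the generic point of $Z$. So $G_1,\dots,G_q$ are part of a regular system of parameters of $X$ at the generic point of $Z$.

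Let $b=e\cdot\lct_Z(\fg)$. By (M2) and (\ref{weights}),
$$A(u)\geq\sum_{j\leq q}u(G_j)+\Big(\frac be-q\Big)u(\fg)\geq b(\alpha-s)+\sum_{j\leq q}(s-a_j).$$
Together with the formula for $A(u)$, this gives
$$b(\alpha-s)\leq A(v)-rs=a\alpha-rs\leq a(\alpha-s).$$
Hence $b\leq a\leq r$, and Proposition \ref{lctbound} applies. Since $\dim Z+1\geq p$, we find from (\ref{assume}) that
$$p\,(e-1-\log e)<\frac{4a}{e}+4\leq\Big(\frac4\kappa+4\Big)p.$$
But $4/\kappa+4<14.9$, whereas $e-1-\log e>15$ for $e\geq19$. This is a contradiction.

We conclude that $\delta(X)>1$. So $X$ is K-stable and admits a K\"ahler--Einstein metric, which proves Theorem \ref{main}. \qed

\end{document}
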